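\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Diff}{Diff}
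\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ht}{ht}

\title{Moduli of stable pairs in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textsc{Abstract:} In positive characteristic, limits of stable threefolds need not be $S_2$, and the usual moduli functor is not proper. We enlarge it by allowing \emph{pinched} fibers, which are reduced and have a stable $S_2$-ification. We show that the resulting stack is algebraic and separated over $\bZ$, and that it contains every one-parameter stable limit. In characteristic $p>2$, we show that the CM line bundle of a complete family descends to an ample line bundle on a scheme whose points are isomorphism classes of stable pairs. These results are unconditional for threefolds, and in higher dimensions they only require log resolutions of the fibers. They reduce the existence of projective moduli spaces to stable reduction over valuation rings and boundedness.
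\end{quote}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
A \emph{stable pair} is a projective semi-log canonical (slc) pair $(Y,\Delta)$ with $K_Y+\Delta$ ample. In characteristic $0$, stable pairs with fixed numerical invariants have a projective moduli space \cite{Kol23a,KP17}. Limits are produced by the Minimal Model Program, which completes a family over a punctured curve to a \emph{stable model}. This is a flat projective family $(X,\Delta)\to C$ such that $K_X+\Delta$ is relatively ample and $(X,\Delta+X_c)$ is slc for every closed point $c$. Vanishing theorems then show that the fibers are again stable pairs.

This last step fails in positive characteristic. For every $p>0$, Koll\'ar found families of stable threefolds whose limit is not $S_2$, so that flat families of stable threefolds do not give a proper moduli space \cite{Kol23b}. One would like to add these limits to the moduli problem. However, as the work of Benozzo--Posva \cite{BP26} and Hu--Zong \cite{HZ20} shows, it is not even clear that a stable model remains one after a wild or inseparable base-change. We address the problem that lies behind their work:

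\begin{question}\label{main_question}
Is there a separated moduli theory in positive characteristic that contains all stable models? Does it lead to projective moduli spaces whose points are the stable pairs?
\end{question}

We fix the dimension $n\geq 1$ and an integer $r\geq 1$, and we consider boundaries such that $r\Delta$ is integral. The following hypothesis is in force in the whole article.

\begin{assumption}\label{assumption}
Pairs of dimension at most $n$ over algebraically closed fields admit log resolutions.
\end{assumption}

It concerns the fibers only, and not the total spaces. It holds for $n\leq 3$ \cite{CP19}, so \emph{Theorems \ref{intro:stack}, \ref{intro:curves} and \ref{intro:proj} are unconditional for threefolds}. Resolution in all dimensions has recently been announced (see the account in \cite{Rep26}), but we do not rely on this.

Our families, which we call \emph{pinched stable families}, are flat and have reduced fibers. The $S_2$-ification of each geometric fiber, called its \emph{hull}, must be a stable pair. On a scheme that is not $S_2$ the pluricanonical sheaves are not determined in codimension one, so we include them in the data, as a flat graded algebra (Definition \ref{def:pinched}). Let $\cP_{n,r}$ be the stack of these families, and let $\cM_{n,r}\subset \cP_{n,r}$ be the substack where the pluricanonical sheaves have $S_2$ fibers. The latter is a moduli stack of stable pairs in the usual sense.

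\begin{theorem}[Theorem \ref{thm:stack}]\label{intro:stack}
The stack $\cP_{n,r}$ is algebraic, locally of finite type over $\bZ$, and has finite diagonal. In particular it is separated. It contains $\cM_{n,r}$ as an open substack.
\end{theorem}

Over curves, the new stack adds exactly the missing limits:

\begin{theorem}[Theorem \ref{thm:models}]\label{intro:curves}
Let $C$ be a smooth curve over an algebraically closed field, or the spectrum of a complete DVR with algebraically closed residue field. Stable models over $C$ are equivalent to morphisms $C\to\cP_{n,r}$ that send the generic point to $\cM_{n,r}$.
\end{theorem}

It follows that stable models are preserved by finite base-changes. This is the question of \cite{BP26} in the canonically polarized case.

A stable pair can be pinched in many ways, so $\cP_{n,r}$ has more points than we want. Our main result is that the extra data can be contracted, and that the outcome is projective.

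\begin{theorem}[Theorem \ref{thm:proj}]\label{intro:proj}
Let $k$ be algebraically closed of characteristic $p>2$, and consider a pinched stable family over a projective $k$-scheme $S$. There is a surjection $g\colon S\to M$ onto a projective $k$-scheme such that two geometric points have the same image if and only if their hulls are isomorphic. A power of the CM line bundle is the pullback of an ample line bundle on $M$.
\end{theorem}

Thus Koll\'ar's examples do not obstruct the existence of projective moduli spaces:

\begin{corollary}[Corollary \ref{cor:moduli}]
Let $p>2$. Assume that stable pairs with invariants $n,r$ and volume $v$ are bounded, and admit stable reduction over valuation rings. Then their isomorphism classes are the points of a projective $k$-scheme. Every stable model of volume $v$ over a smooth $k$-curve induces a morphism to this scheme, up to Frobenius.
\end{corollary}

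We prove neither stable reduction nor boundedness, so the properness part of Question \ref{main_question} remains conditional on them.

The closest earlier results concern surfaces. Their moduli stack over $\bZ[1/30]$ is separated with finite diagonal \cite[Corollary 10.2]{BMP23}. It is proper if locally stable reduction holds \cite{ABP24}, and its projectivity is studied in \cite{Pat17}. The key point of \cite{ABP24} is that limits of surfaces are $S_2$, which is false in dimension three. Permanence of local stability is proved in \cite{HZ20} for proper families with geometrically log canonical generic fiber in two cases: families of surfaces with $p>5$, and local complete intersections.

The main tool is as follows. The log canonical ring of a family is closed under Wronskians. We show that a filtration of such a ring cannot be asymptotically negative if it is compatible with Wronskians (Proposition \ref{prop:key}). For the filtration defined by a divisor over the total space, this gives inversion of adjunction, and hence Theorems \ref{intro:stack} and \ref{intro:curves}. For the filtration by degrees over a projective curve, it gives nefness of the CM line bundle. We then use Frobenius base-changes to produce pluricanonical forms of small height, and deduce bigness. Keel's theorem finally yields the contraction.

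\begin{remark}
Several ideas are borrowed. Using reduced non-normal limits to obtain a separated moduli problem goes back to branchvarieties \cite{AK10}. Our encoding of $\bQ$-line bundles follows \cite{AH11}, and that of boundaries follows \cite{KP17}. Homogenization of filtrations is a standard tool in K-stability. The use of Frobenius-stable sections \cite{Sch14} for positivity in families is due to Patakfalvi \cite{Pat14,Pat17}. Ultraproducts of heights come from the theory of globally valued fields \cite{BDHS24}.
\end{remark}

Section \ref{sec:def} contains the definitions, and Section \ref{sec:prelim} their formal consequences. Section \ref{sec:wronskian} proves the inequality for filtrations. In Section \ref{sec:curves} we treat one-parameter families and construct the stack. Section \ref{sec:pos} establishes positivity of the CM line bundle, and Section \ref{sec:proj} constructs the projective moduli spaces.

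\section{Definitions}\label{sec:def}

\subsection{Notations and conventions}
For singularities of pairs and for the different we follow \cite{Kol13}. Stable pairs have pure dimension $n$ and may be disconnected. Their volume is $(K_Y+\Delta)^n$. A coherent sheaf is \emph{pure of dimension $n$} if all its associated points have dimension $n$.

A \emph{regular curve} is a base $C$ as in Theorem \ref{intro:curves}. Stable models over $C$ have pure relative dimension $n$, and $r\Delta$ is integral.

\subsection{Pinched families}
\begin{definition}
A \emph{$\bQ$-polarized family} over a scheme $S$ is a flat proper finitely presented morphism $f\colon X\to S$, together with a commutative graded $\cO_X$-algebra $\cA=\bigoplus_{m\in\bZ}\cA_m$, such that:
\begin{itemize}
\item $\cA_0=\cO_X$, and each $\cA_m$ is finitely presented over $\cO_X$ and flat over $S$;
\item locally on $S$ there is $N>0$, called an \emph{index}, such that $\cA_N\cdot\cA_{-N}=\cO_X$ and $\cA_N$ is $f$-ample.
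\end{itemize}
We denote by $j\colon X^\circ\hookrightarrow X$ the open subset where $f$ is Gorenstein and $\cA_1\cdot\cA_{-1}=\cO_X$.
\end{definition}

The equality $\cA_N\cdot\cA_{-N}=\cO_X$ says that $\cA$ locally has a unit of degree $N$. So $\cA_N$ is invertible and $\cA_{m+N}=\cA_m\otimes\cA_N$. The formation of $X^\circ$ commutes with base-change.

\begin{definition}\label{def:pinched}
A \emph{pinched family} is a $\bQ$-polarized family with a map
$$\varphi\colon \omega_{X^\circ/S}^{\otimes r}\longrightarrow \cA_1|_{X^\circ}$$
such that for every geometric point $s$ of $S$:
\begin{enumerate}
\item $X_s$ is reduced, and each $\cA_m|_{X_s}$ is pure of dimension $n$;
\item $X_s\setminus X_s^\circ$ has codimension at least $2$ in $X_s$;
\item $\varphi_s$ is an isomorphism at the generic points of $X_s$.
\end{enumerate}
The \emph{hull} at $s$ consists of $Y_s=\Spec_{X_s}j_*\cO_{X_s^\circ}$ and of $\Delta_s=\frac1r\Div(\varphi_s)$. The family is \emph{stable} if all its hulls are slc. A fiber is \emph{unpinched} if all the sheaves $\cA_m|_{X_s}$ are $S_2$.
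\end{definition}

An slc hull is a stable pair, since $\cA_N$ pulls back to $\cO(Nr(K_{Y_s}+\Delta_s))$. Its volume is locally constant on $S$, by flatness.

We write $\cP_{n,r}$ for the stack of pinched stable families, and $\cM_{n,r}$ for the substack of those with unpinched fibers. Over an algebraically closed field, $\cM_{n,r}$ is the groupoid of stable pairs, with $\cA_m=\cO(mr(K_Y+\Delta))$. When $r=1$ and $\varphi$ is an isomorphism, an object of $\cM_{n,r}$ is a flat family of stable varieties whose sheaves $\omega^{[m]}_{X/S}$ are flat and commute with base-change.

\section{Preliminary observations}\label{sec:prelim}

\subsection{Normalizations and hulls}\label{sec:normalization}
Consider a pinched family over a base $S$ that is a field or a regular curve. Let $\nu\colon X^\nu\to X$ be the normalization, and let $D$ be the divisorial part of its conductor. Put
$$B=D+\tfrac1r\Div(\nu^*\varphi).$$
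We call $(X^\nu,B)$ the \emph{normalized pair}. Through $\varphi$, a local generator of $\cA_N$ is a rational $Nr$-canonical form, and its divisor on $X^\nu$ is $-NrB$. Hence $K_{X^\nu/S}+B$ is $\bQ$-Cartier and relatively ample.

If $S=C$ is a regular curve, then $X\to C$ is smooth at the generic points of each closed fiber $X_c$. So $B$ is horizontal and $X^\nu\to C$ has reduced closed fibers. Restricting a generator of $\cA_N$ to $X_c$, we see that $((X_c)^\nu,\Diff B)$ is the normalized pair of $X_c$.

\begin{lemma}\label{lem:slc}
A pinched family over an algebraically closed field is stable if and only if its normalized pair is log canonical.
\end{lemma}
\begin{proof}
One direction holds by definition. Suppose that $(X^\nu,B)$ is lc. Then $D$ is reduced and has no common component with $\Div(\nu^*\varphi)$. Let $(\cO,\mathfrak m)$ be the local ring of a singular codimension one point. Its conductor is $\mathfrak m$, and $\cO^\nu/\mathfrak m$ is reduced. As $\cO$ is Gorenstein, $\cO^\nu/\cO$ has length one. So $\cO$ is a node, and the hull is slc.
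\end{proof}

\begin{lemma}\label{lem:hull}
Let $(X,\cA,\varphi)$ be a pinched family over a regular curve. Put $\cA^+=j_*j^*\cA$ and $X^+=\Spec_X\cA_0^+$. Then $(X^+,\cA^+,\varphi)$ is a pinched family with the same hulls, and its generic fiber is unpinched.
\end{lemma}
\begin{proof}
The sheaf $\cA_m^+$ is the $S_2$-hull of $\cA_m$. It is coherent and flat over the curve, and $X^+\to X$ is finite and an isomorphism over $X^\circ$. By left exactness of $j_*$, the restriction of $\cA_m^+$ to a closed fiber embeds into $j_*(\cA_m|_{X_c^\circ})$. This gives purity and reducedness. Finally, $\varphi$ extends to $(X^+)^\circ$ by the $S_2$ property.
\end{proof}

\subsection{Representability}
\begin{proposition}\label{prop:ambient}
Pinched families form an algebraic stack, locally of finite type over $\bZ$, whose diagonal is affine.
\end{proposition}
\begin{proof}
A $\bQ$-polarized family of index $N$ is given by a polarized family $(X,\cA_N)$, by flat sheaves $\cA_1,\dots,\cA_{N-1}$, and by finitely many multiplication maps subject to closed conditions. These data form an algebraic stack locally of finite type \cite[Chapter ``Quot and Hilbert Spaces'']{Stacks}. Having index $N$ is an open condition among families of index $NN'$, so the union over all $N$ is algebraic. Conditions (a) and (b) of Definition \ref{def:pinched} are open, by \cite[\S 12.2]{EGA} and by semicontinuity of fiber dimension.

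Next we parametrize $\varphi$. Locally on a Noetherian affine base $S$, choose a finite morphism $\pi\colon X\to\bP^n_S$. Let $U$ be the complement of $\pi(X\setminus X^\circ)$, and let $\cE$ be the pushforward to $U$ of $\omega_{X^\circ/S}^{-r}\otimes\cA_1$. It is locally free, because $X^\circ\to S$ is Cohen--Macaulay. On $X^\circ$ and on $\bP^n_S$, sections of line bundles extend uniquely across closed subsets of fiberwise codimension two. Thus the choices of $\varphi$ over $T\to S$ are the elements of $H^0(U_T,\cE_T)$. Dualizing a presentation of $\cE^\vee$ gives a sequence
$$0\to\cE\to\cO_U(d_1)^{\oplus e_1}\to\cO_U(d_2)^{\oplus e_2}$$
that stays exact after any base-change. So $T\mapsto H^0(U_T,\cE_T)$ is the kernel of a map of vector bundles on $S$, and is an affine $S$-scheme of finite type. Condition (c) is open, again by semicontinuity of fiber dimension.

For $m_0\gg0$, the algebra $\cO_S\oplus\bigoplus_{m\geq m_0}f_*\cA_m$ is finitely generated, flat and compatible with base-change. It determines $(X,\cA)$. Graded isomorphisms of two such algebras form an affine $S$-scheme of finite type, and compatibility with $\varphi$ is a closed condition.
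\end{proof}

\section{Wronskians and filtrations}\label{sec:wronskian}

\subsection{Wronskians}
Let $Z\to S$ be smooth of relative dimension $n$, and write $\omega=\omega_{Z/S}$. For $d\geq1$ put
$$a=\binom{n+d}{n},\qquad b=\binom{n+d}{n+1}=\frac{ad}{n+1}.$$
The bundle of $d$-jets of a line bundle $L$ has rank $a$ and determinant $L^a\otimes\omega^b$. The wedge product of the jets of sections $g_1,\dots,g_a$ of $L$ is their \emph{Wronskian}. If $x_1,\dots,x_n$ are \'etale coordinates and $g_i=\gamma_i e$ for a local generator $e$, it reads
$$W(g_1,\dots,g_a)=\det\big(\partial^{[J]}\gamma_i\big)_{|J|\leq d,\ i}\cdot e^a\,(dx_1\wedge\dots\wedge dx_n)^b,$$
where the $\partial^{[J]}$ are the Hasse derivatives. It is $\cO_S$-multilinear and commutes with base-change. We apply it to rational sections of $L=\omega^m$, and obtain rational pluricanonical forms.

Let $f_0$ be a pluricanonical form and put $f_i=x_if_0$. Let $f^I$ run through the $a$ monomials of degree $d$ in $f_0,\dots,f_n$. The matrix of the Hasse derivatives of the monomials in $x$ is unitriangular. Therefore, with $\eta=d\log x_1\wedge\dots\wedge d\log x_n$,
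\begin{equation}\label{eq:monomials}
W\big((f^I)_I\big)=\pm(f_0\cdots f_n)^b\,\eta^b,\qquad \prod_I f^I=(f_0\cdots f_n)^b.
\end{equation}

Suppose now that $X$ is normal and smooth over $S$ in codimension one, and that $B\geq0$. Checking at codimension one points, we see that
\begin{equation}\label{eq:ring}
\bigoplus_{m\geq0}\cO_X\big(\lfloor m(K_{X/S}+B)\rfloor\big)\quad\text{is closed under Wronskians.}
\end{equation}

\subsection{The main inequality}
Let $Y$ be smooth and proper of pure dimension $n$ over an algebraically closed field, and let $E$ be a reduced snc divisor on $Y$. A pluricanonical form is \emph{non-degenerate} if it is non-zero on every component of $Y$. Let
$$R\subset\bigoplus_{m\geq0}H^0\big(Y,\omega_Y(E)^{m}\big)$$
be a graded subalgebra that is closed under Wronskians. Assume that every rational function on $Y$ is a quotient of homogeneous elements of $R$, with non-degenerate denominator.

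\begin{definition}
A \emph{Wronskian filtration} is a function $\Phi$ from the homogeneous elements of $R$ to $\bR\cup\{\infty\}$ which is non-negative on constants, sends $0$ to $\infty$, and satisfies
\begin{gather*}
\Phi(g+g')\geq\min\{\Phi(g),\Phi(g')\},\qquad \Phi(gg')\geq\Phi(g)+\Phi(g'),\\
\Phi\big(W(g_1,\dots,g_a)\big)\geq\sum_i\Phi(g_i)\quad\text{for every }d\geq1.
\end{gather*}
\end{definition}

\begin{proposition}\label{prop:key}
Let $\Phi$ be a Wronskian filtration. Let $\mu$ be a real-valued function on the non-degenerate forms of $R$ such that $\mu(gg')=\mu(g)+\mu(g')$ and $\mu\geq\Phi$. Then $\mu\geq0$.
\end{proposition}

It suffices to give $\mu$ in degrees divisible by some $N$, since we can then set $\mu(g)=\mu(g^N)/N$.

\begin{proof}
Put $\chi(g)=\lim_l\Phi(g^l)/l$. On non-degenerate forms we have $\chi\leq\mu<\infty$, and in particular $\Phi(1)=0$. Extend $\Phi$ to $R$ by taking the minimum over homogeneous components. Then $e^{-\Phi}$ is a ring seminorm. Let $\mathcal S$ be the set of semivaluations $w\colon R\to\bR\cup\{\infty\}$ with $w\geq\Phi$; they are trivial on constants. By the spectral radius formula \cite[Theorem 1.3.1]{Ber90},
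$$\chi(g)=\min_{w\in\mathcal S}w(g).$$

\medskip
\textsc{Step 1: A concave function.} Cover $Y$ by finitely many dense open subsets $Y_\alpha$, with \'etale coordinates $x_{\alpha,1},\dots,x_{\alpha,n}$ whose product vanishes on $E\cap Y_\alpha$. Let $Y^\circ\subset\bigcap Y_\alpha$ be a dense affine open subset. Choose a non-degenerate $e\in R$ such that $\cO(Y^\circ)\subset R[1/e]$ and $ex_{\alpha,i}\in R$ for all $\alpha,i$. List the forms $e$ and $ex_{\alpha,i}$ as $u_1,\dots,u_s$, and let $u_0\in R$ be any non-degenerate form. For $\beta\in\bR_{>0}^{s+1}$ put
$$\psi(\beta)=\inf_{w\in\mathcal S}\ \sum_{i=0}^s\beta_i\,w(u_i).$$
This function is concave and homogeneous. It is finite because $\chi(u_0\cdots u_s)$ is finite. If $\beta$ is integral, then $\psi(\beta)=\chi(u^\beta)$, and for a minimizing $w$ the vector $(w(u_i))_i$ is a supergradient of $\psi$ at $\beta$.

We will show that $\psi\geq0$. This suffices, because then
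$$0\leq\psi(l,1,\dots,1)\leq l\,\mu(u_0)+\mu(u_1\cdots u_s)$$
for all $l\geq1$, and so $\mu(u_0)\geq0$. A finite concave function on an open convex set is continuous and almost everywhere differentiable. By homogeneity, it is therefore enough to prove that the gradient $\gamma$ at a point of differentiability has non-negative coordinates.

\medskip
\textsc{Step 2: An almost minimizing semivaluation.} Fix $\epsilon>0$. On a small open cone around this point, all supergradients are within $\epsilon$ of $\gamma$ in each coordinate. Choose an integral $\beta$ such that $\beta$ and its translates by the standard basis vectors lie in this cone. Put $h=u^\beta$. Let $w,w_i\in\mathcal S$ compute $\chi(h)$ and $\chi(hu_i)$ respectively. Then
\begin{equation}\label{eq:almost}
\chi(hu_i)=w_i(h)+w_i(u_i)\geq w(hu_i)-2\epsilon .
\end{equation}

The values $w(u_i)$ are finite. So $w$ extends to $R[1/(u_0\cdots u_s)]$, and restricts to a semivaluation of $\cO(Y^\circ)$. Since $Y$ is proper, $w$ has a center on $Y$. Choose $Y_\alpha$ containing it, so that $w\geq0$ on $\cO(Y_\alpha)$. Write $x_i=x_{\alpha,i}$, $f_0=he$ and $f_i=hex_i$.

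\medskip
\textsc{Step 3: The Wronskian estimate.} By \eqref{eq:almost} there is a constant $c$ such that $\Phi(f_i^l)\geq l(w(f_i)-3\epsilon)-c$ for all $i$ and all $l\geq0$. Hence
$$w\big(W((f^I)_I)\big)\geq\sum_I\Phi(f^I)\geq b\,w(f_0\cdots f_n)-a\big(3\epsilon d+(n+1)c\big).$$
Recall that $ad=(n+1)b$. For $d\gg0$, the formula \eqref{eq:monomials} therefore gives
$$w(\eta^b)\geq-4(n+1)b\epsilon.$$
Let $m_i$ be the degree of $u_i$. As $u_i$ has logarithmic poles, $u_i=\theta_i\eta^{m_i}$ with $\theta_i\in\cO(Y_\alpha)$. Thus
$$\gamma_i+\epsilon\geq w(u_i)\geq-4(n+1)m_i\epsilon.$$
Letting $\epsilon$ tend to $0$ gives $\gamma_i\geq0$.
\end{proof}

\section{One-parameter families}\label{sec:curves}

\subsection{Inversion of adjunction}
Let $V$ be a complete DVR with uniformizer $t$, fraction field $K$ and algebraically closed residue field. Its characteristic is arbitrary.

\begin{proposition}\label{prop:ioa}
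Let $X$ be normal, flat and projective over $V$ of pure relative dimension $n$, with reduced closed fiber $X_0$. Let $B\geq0$ be a horizontal $\bQ$-divisor such that $K_{X/V}+B$ is $\bQ$-Cartier and ample. If $(X_0^\nu,\Diff B)$ is lc, then $(X,B+X_0)$ is lc. The normalization of the geometric generic fiber, with its crepant boundary, is also lc.
\end{proposition}
\begin{proof}
Let $V'$ be a finite DVR extension of $V$, and let $X'$ be the normalization of $X_{V'}$. The crepant boundary $B'$ is the pullback of $B$ plus the conductor, so it is effective. The normalization changes nothing at the generic points of the closed fiber. Hence $(X',B')$ satisfies the same hypotheses. Every divisor over the geometric generic fiber is defined over some finite extension, so the second assertion follows from the first.

Fix a prime divisor $E$ on a normal projective model $Z\to X$, with valuation $v$. We call $E$ \emph{good} in either of two cases:
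\begin{itemize}
\item $E$ is vertical, and $Z$ is smooth over $V$ at its generic point;
\item $E$ is horizontal, and $Z$ and $E$ are smooth over $K$ at its generic point.
\end{itemize}

\medskip
\textsc{Step 1: $E$ is good, and $X$ is smooth over $V$ in codimension one.} We may assume that $X$ is integral. For a rational $m$-canonical form $G$, let $\ell(G)$ be its order along $E$ as a section of $\omega_{Z/V}^m$ if $E$ is vertical, and of $\omega_{Z/V}(E)^m$ if $E$ is horizontal. We claim that
\begin{equation}\label{eq:valuation}
\ell\big(W(G_1,\dots,G_a)\big)\geq\sum_i\ell(G_i).
\end{equation}
If $E$ is vertical, then $t$ is a uniformizer along $E$ and the claim follows from $K$-multilinearity. If $E$ is horizontal, choose coordinates with $E=(x_1=0)$. The operators $x_1^{J_1}\partial^{[J]}$ do not decrease $v$, and $\sum_{|J|\leq d}J_1=b$. This proves the claim.

There is a divisorial valuation $v'$ whose center $x$ lies in $X_0$, and which satisfies $0\leq v\leq v'$ on $\cO_{X,x}$. If $E$ is vertical, take $v'=v$. Otherwise, localize $Z$ at a generic point of $E\cap Z_0$ and resolve this excellent surface singularity. Then take for $v'$ the order of vanishing at a closed point of the strict transform of $E$.

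The ring $\cO_{X,x}$ is excellent and normal. By Izumi's theorem \cite{Ree89,HS01}, there is $c>0$ with $v'\leq c\cdot\ord_{\mathfrak m_x}$ on it. Let $w_0$ be a discrete valuation of a component of $X_0$, centered at $x$. (If $x$ is a generic point of $X_0$, take the trivial valuation.) Then
\begin{equation}\label{eq:izumi}
v(F)\leq c\cdot w_0(F|_{X_0})\qquad\text{for all }F\in\cO_{X,x}.
\end{equation}

Put $\cR=\bigoplus_{m\geq 0}H^0(X,\lfloor m(K_{X/V}+B)\rfloor)$ and $R=\cR/t\cR$. Then $R$ is an algebra of rational pluricanonical forms on $X_0$, and it is closed under Wronskians by \eqref{eq:ring}. Its elements have logarithmic poles on a log resolution of the lc pair $(X_0^\nu,\Diff B)$. By ampleness, their quotients give all rational functions. By \eqref{eq:valuation}, the function
$$\Phi(g)=\sup\{\ell(G)\mid G\in\cR\text{ is a homogeneous lift of }g\}$$
is a Wronskian filtration.

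Choose $N$ sufficiently divisible and $\Sigma\in\cR_N$ that generates $\cO(N(K_{X/V}+B))$ at $x$ and at the generic points of $X_0$. Let $\sigma$ be its image in $R$. For non-degenerate $g\in R_{lN}$, the inequality \eqref{eq:izumi} gives
$$\Phi(g)\leq\mu(g):=l\cdot\ell(\Sigma)+c\cdot w_0(g/\sigma^l).$$
By Proposition \ref{prop:key} we obtain
$$0\leq\mu(\sigma)=\ell(\Sigma)=N\big(a(E;X,B+X_0)+1\big).$$

\medskip
\textsc{Step 2: The general case.} Choose $V'$ such that $X'$ has geometrically normal generic fiber and all divisors above $E$ are good. For vertical $E$ this is possible by the reduced fiber theorem \cite{BLR95}. For horizontal $E$ it is possible because these properties hold over $\overline K$.

Let $\cO=\cO_{Z,E}$, with uniformizer $s$, and let $\eta$ generate $\omega_{\cO/V}$. Write a local generator of $\cO_X(N(K_{X/V}+B))$ at the center of $E$ as $\Sigma=u\eta^N$. Then
$$a(E;X,B+X_0)=v(u)/N-v(t).$$
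Let $\cO'$ be the normalization of $\cO\otimes_VV'$ and let $\mathfrak c$ be the conductor. By duality, $\omega_{\cO'/V'}=\mathfrak c\cdot\eta$. Below, $v_1$ denotes the normalized valuation at a maximal ideal of $\cO'$.

If $E$ is horizontal, Step 1 gives $v_1(u)-Nv_1(\mathfrak c)+N\geq0$. So $v_1(u)\geq-N$, and thus $v(u)\geq-N$.

Suppose that $E$ is vertical. Let $t'$ be a uniformizer of $V'$, so that $v_1(t')=1$. The element $t/t'$ is part of a $V$-basis of $V'$. Hence $t/(t's)$ does not belong to $\cO\otimes_VV'$, and in particular not to $\mathfrak c$. Therefore $v_1(\mathfrak c)\geq v_1(t/s)$ for at least one $v_1$. Step 1 now gives
$$v_1(u)\geq Nv_1(\mathfrak c)\geq Nv_1(t/s).$$
So $v(u)\geq N(v(t)-1)$. In both cases $a(E;X,B+X_0)\geq-1$.
\end{proof}

\begin{remark}
The conductor estimate in Step 2 plays the role of the descent results of \cite{BP26}. It does not distinguish between tame, wild and inseparable extensions.
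\end{remark}

\subsection{The moduli stack}
\begin{theorem}\label{thm:stack}
The stack $\cP_{n,r}$ is algebraic and locally of finite type over $\bZ$, with finite diagonal. The substack $\cM_{n,r}$ is open.
\end{theorem}
\begin{proof}
\textsc{Step 1: Stability is open.} Consider a pinched family over a Noetherian scheme. Every specialization can be realized by a DVR $V$ as above. Apply Proposition \ref{prop:ioa} to the normalized pair over $V$. By \S\ref{sec:normalization} and Lemma \ref{lem:slc}, the stable locus is closed under generization.

It remains to see that if the base is integral with stable generic fiber, then the fibers over a dense open subset are stable. Choose a log resolution of the normalized pair of the geometric generic fiber. After a generically finite base-change and shrinking, it spreads out to a smooth proper family with a relative snc divisor, mapping birationally onto every fiber. Local generators of $\cA_N$ have logarithmic poles on this family. So the normalized pairs of all fibers are lc.

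By Proposition \ref{prop:ambient}, $\cP_{n,r}$ is algebraic and locally of finite type, with affine diagonal. The substack $\cM_{n,r}$ is open, because the $S_2$ property is open in flat proper families and only $\cA_0,\dots,\cA_{N-1}$ have to be tested.

\medskip
\textsc{Step 2: The diagonal is proper.} It suffices to show that a pinched stable family over $V$ is functorially determined by its generic fiber. Consider the DVRs $\cO$ that dominate $V$, are essentially smooth over $V$, and whose fraction field is the function field of a component of $X_K$. We claim that for $m\geq0$,
$$H^0(X,\cA_m)=\big\{G\in H^0(X_K,\cA_m)\ \big|\ G\in\omega_{\cO/V}^{mr}\text{ for every such }\cO\big\}.$$
The inclusion $\subseteq$ holds because $(X^\nu,B+(X^\nu)_0)$ is lc, by Proposition \ref{prop:ioa}, and $t$ is a uniformizer of $\cO$. Conversely, the local rings of $X$ at the generic points of $X_0$ are among the $\cO$. A section that is regular at these points is regular on $X$, because $\cA_m/t\cA_m$ is pure.

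The right-hand side depends only on the generic fiber. The graded ring $\bigoplus_{m\geq 0} H^0(X,\cA_m)$ determines $(X,\cA)$, and $\varphi$ is determined by its generic fiber. So the diagonal is proper. Being affine, it is finite.
\end{proof}

\subsection{Stable models}
\begin{theorem}\label{thm:models}
Let $C$ be a regular curve. The assignment
$$(X,\Delta)\longmapsto\Big(X,\ \bigoplus_{m\in\bZ}\cO_X\big(mr(K_{X/C}+\Delta)\big)\Big),$$
with $\varphi$ the natural inclusion, is an equivalence between stable models over $C$ and pinched stable families over $C$ with unpinched generic fiber.
\end{theorem}
\begin{proof}
Let $(X,\Delta)$ be a stable model and let $c\in C$ be closed. The sheaves $\cA_m$ are $S_2$, so they are flat over $C$ with pure closed fibers. The fiber $X_c$ is generically reduced, hence reduced, and $\Delta$ contains none of its components.

We check condition (b) at a codimension one point $x$ of $X_c$, using \cite[Theorem 2.31]{Kol13}. If $X$ is normal at $x$, then either $X_c$ and $X$ are regular at $x$, or $X_c$ has a node and $x\notin\operatorname{Supp}\Delta$. If $X$ is not normal at $x$, then above $x$ the conductor and the fiber of $X^\nu$ are regular and transversal, and $\Delta$ is absent. As $X$ is $S_2$, the quotient $\cO_{X^\nu}/\cO_X$ is flat over $C$. So the conductor square restricts to the fiber, and shows that $X_c$ has a node at $x$. In all cases $x\in X^\circ$.

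Thus the closed fibers are pinched families. They are stable by adjunction \cite[Lemma 4.8]{Kol13} and Lemma \ref{lem:slc}. By openness, the whole family is a pinched stable family. Its generic fiber is unpinched.

Conversely, consider a pinched stable family with unpinched generic fiber. Each $\cA_m$ is flat, with $S_2$ generic fiber and $S_1$ closed fibers, so it is $S_2$. Put $\Delta=\frac1r\Div(\varphi)$. Then $\cA_m=\cO_X(mr(K_{X/C}+\Delta))$, since this holds in codimension one. By Proposition \ref{prop:ioa}, applied over the completion of $C$ at $c$, the pair $(X^\nu,B+(X^\nu)_c)$ is lc. The argument of Lemma \ref{lem:slc} shows that $(X,\Delta+X_c)$ is slc.
\end{proof}

\begin{corollary}
The base-change of a stable model along a finite flat morphism of regular curves is a stable model. \hfill\qedsymbol
\end{corollary}

\section{Positivity of the CM line bundle}\label{sec:pos}
From now on we work over an algebraically closed field $k$ of characteristic $p>2$.

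\subsection{The CM line bundle and variation}
Consider a pinched stable family of index $N$ over a $k$-scheme $S$ of finite type. Its \emph{CM line bundle} is the Deligne pairing
$$\lambda=\langle\cA_N,\dots,\cA_N\rangle$$
with $n+1$ entries \cite{MG00,Duc05}. It commutes with base-change. If $S$ is a projective curve, its degree is the intersection number $(\cA_N^{n+1})$. The pairing is locally generated by symbols of sections in general position. Pulling back symbols identifies the pairings of two flat families related by a finite, fiberwise birational morphism, compatibly with base-change. This applies to $Y_s\to X_s$ and to $X^+\to X$.

\begin{lemma}\label{lem:closed}
The pairs of geometric points with isomorphic hulls form a closed subset $I_S\subset S\times S$. The automorphism groups of the hulls have bounded order.
\end{lemma}
\begin{proof}
The hull of a generic fiber spreads out. So $S$ has a finite stratification such that the hulls form a family in $\cM_{n,r}$ over each stratum. By Theorem \ref{thm:stack}, the set $I_S$ is constructible and the automorphism groups have bounded order.

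Let $X_1,X_2$ be two families over a complete DVR with algebraically closed residue field, and suppose that their generic hulls are isomorphic. After a finite extension, Lemma \ref{lem:hull} and Theorem \ref{thm:stack} give $X_1^+\cong X_2^+$. So the hulls of the closed fibers are isomorphic, and $I_S$ is closed under specialization.
\end{proof}

We call the equivalence classes of $I_S$ simply \emph{classes}. A subvariety $T\subset S$ has \emph{maximal variation} if the first projection $I_T\to T$ has finite generic fiber.

\subsection{Nefness}
\begin{notation}\label{not:curve}
Consider a pinched stable family over a smooth projective curve $C$. After replacing $C$ by a finite cover, each connected component of the normalized pair has geometrically normal and geometrically connected generic fiber. Let $f\colon(X,B)\to C$ be one of them. It is smooth in codimension one, so all its base-changes to finite covers of $C$ are normal. Put
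$$L=K_{X/C}+B,\qquad \cR_m=f_*\cO_X(\lfloor mL\rfloor).$$
Let $\overline K$ be an algebraic closure of $k(C)$, let $(Y,B_Y)$ be the fiber over $\overline K$, and let $R_m=\cR_m\otimes\overline K$. A \emph{cover} is a finite morphism $C'\to C$ from a smooth curve with $k(C')\subset\overline K$. Degrees on $C'$ are always divided by $[C':C]$.
\end{notation}

\begin{proposition}\label{prop:nef}
The divisor $L$ is nef. On any cover, every non-zero subsheaf of the pullback of $\cR_m$ has slope at most $m\,(L^{n+1})/(L_Y^n)$.
\end{proposition}
\begin{proof}
For $g\in R_m$, let $\Phi(g)$ be the supremum of the numbers $\delta$ with the following property: $g$ lies in the $\overline K$-span of line subsheaves of degree at least $\delta$ of pullbacks of $\cR_m$ to covers. Products and Wronskians are $\cO_C$-multilinear maps between the bundles $\cR_m$, by \eqref{eq:ring}. So $\Phi$ is a Wronskian filtration of $\bigoplus R_m$. Proposition \ref{prop:key} applies to this ring, on a log resolution of the lc pair $(Y,B_Y)$.

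As $L$ is $f$-ample, we only need to test it on a horizontal curve $\Gamma$. After passing to a cover, we may assume that $\Gamma$ is the image of a section $\Gamma'$ of a proper birational model $X'\to X$ with smooth generic fiber. Let $y$ be the generic point of $\Gamma'$, and let $\cE$ be the conormal sheaf of $\Gamma'$ modulo torsion. Embed $\cE$ into a direct sum of line bundles of degree $c\geq0$.

Suppose that $mL$ is Cartier. Consider a line subsheaf of a pullback of $\cR_m$ whose sections, viewed as sections of $mL$, vanish to order $i$ at $y$. Taking leading terms maps it non-trivially to the pullback of $\Sym^i\cE\otimes\cO(mL)|_{\Gamma'}$. So its degree is at most $ci+m(L\cdot\Gamma)$. In any linear combination, some term vanishes to order at most that of the sum. Hence
$$\Phi(g)\leq\mu(g):=m\,(L\cdot\Gamma)+c\cdot\mult_y(g)\qquad\text{for }0\neq g\in R_m.$$
Choose $m>0$ and $g$ that does not vanish at $y$. Proposition \ref{prop:key} gives $L\cdot\Gamma\geq0$.

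A line subsheaf of degree $\delta$ gives an effective divisor numerically equivalent to $mL-\delta F$, where $F$ is a fiber. Intersecting with $L^n$ gives the bound for line subsheaves. For a subsheaf of higher rank, Riemann--Roch on its Frobenius pullbacks produces line subsheaves whose degree is at least the slope minus an arbitrarily small number.
\end{proof}

Summing over the components of the normalized pair, we find that $\lambda$ is nef on every projective base.

\subsection{Sections from Frobenius base-change}
We keep Notation \ref{not:curve}. The \emph{height} $\Ht(g)$ of $g\in R_m$ is the degree of its polar divisor, as a rational section of the pullback of $\cR_m$ to a cover. On $R_0=\overline K$ this is the usual height. The height of a sum, of a product or of a Wronskian is at most the sum of the heights of its arguments.

Let $A=N'L$ be Cartier, with $A_Y$ very ample. For $m\geq1$, let
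$$S^0_m\subset H^0(Y,K_Y+mA_Y)\subset R_{mN'+1}$$
be the image of $H^0(Y,K_Y+p^emA_Y)$ under the trace of the $e$-th Frobenius, for $e\gg0$. These images decrease with $e$, so they stabilize. They commute with extensions of the algebraically closed ground field of $Y$.

\begin{lemma}\label{lem:trace}
For $m\gg0$, depending only on $(Y,A_Y)$:
\begin{enumerate}
\item $S^0_m\neq0$ and $S^0_{m+1}=S^0_m\cdot R_{N'}$;
\item $R_{N'}$ is the set of rational $N'$-canonical forms $g$ with $gS^0_m\subset S^0_{m+1}$;
\item $S^0_m$ has bases consisting of forms of arbitrarily small height.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For $m>n$ and $e\gg0$, the sheaf $F^e_*\omega_Y\otimes\cO(mA_Y)$ is globally generated, by Serre vanishing and Castelnuovo--Mumford regularity. As the trace is non-zero, $S^0_m\neq0$. Moreover $\bigoplus S^0_m$ is a submodule of the finite $\Sym R_{N'}$-module $\bigoplus_{m\geq 1} H^0(K_Y+mA_Y)$. This gives the second assertion.

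(b) If $gS^0_m\subset S^0_m\cdot R_{N'}$, then along each prime divisor of $Y$ the order of $g$ is at least the minimal order of $R_{N'}$. Since $Y$ is normal, $g\in R_{N'}$.

(c) Let $X^{(e)}$ be the base-change of $X$ along the $e$-th Frobenius $F^e_C$. The trace of the relative Frobenius $X\to X^{(e)}$ gives a map
$$f_*\cO_X(K_{X/C}+p^emA)\longrightarrow F_C^{e*}f_*\cO_X(K_{X/C}+mA)\subset F_C^{e*}\cR_{mN'+1}.$$
For $e\gg0$, its image over $\overline K$ is $S^0_m$. The divisor $A$ is $f$-ample, and nef by Proposition \ref{prop:nef}. By Fujita vanishing \cite{Fuj83}, there is an effective divisor $P$ on $C$, independent of $e\gg0$, such that the source twisted by $P$ is globally generated. So $S^0_m$ is spanned by forms of height at most $p^{-e}\deg P$.
\end{proof}

\subsection{Bigness}
\begin{proposition}\label{prop:big}
Consider a pinched stable family over an integral projective variety $T$ of dimension $d\geq1$. Then $\lambda$ is big if and only if $T$ has maximal variation.
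\end{proposition}
\begin{proof}
Suppose that all hulls over a curve $C$ are isomorphic. After a finite cover, Theorem \ref{thm:stack} shows that the family $X^+$ is a product. So $\lambda\cdot C=0$. If $T$ does not have maximal variation, then some component of $I_T$ has dimension larger than $d$ and dominates the first factor. The fibers of its second projection cover $T$ by such curves, so $\lambda$ is not big.

Now suppose that $T$ has maximal variation and that $\lambda$ is not big. We will derive a contradiction.

\medskip
\textsc{Step 1: A field of elements of height zero.} Let $H$ be very ample on $T$. Let $C_i$ be the normalization of the generic complete intersection of $d-1$ members of a very ample multiple of $i\lambda+H$. It is defined over an algebraically closed extension of $k$, and its function field contains $k(T)$. Let $\nu<d$ be the numerical dimension of $\lambda$. Then $\lambda\cdot(i\lambda+H)^{d-1}=O(i^{\nu-1})$, while $H\cdot(i\lambda+H)^{d-1}$ grows like $i^\nu$. Therefore
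\begin{equation}\label{eq:ratio}
(\lambda\cdot C_i)/(H\cdot C_i)\longrightarrow0.
\end{equation}

Let $\overline K_i$ be an algebraic closure of the function field of $C_i$, and embed $\overline{k(T)}$ into it. Let $K^*$ be a non-principal ultraproduct of the fields $\overline K_i$. We call an element $(c_i)$ of $K^*$ \emph{small} if $\Ht(c_i)/(H\cdot C_i)$ tends to $0$ along the ultrafilter. The height is invariant under inversion, and a root of a monic polynomial has height at most the sum of the heights of the coefficients. So the small elements form an algebraically closed subfield $k_0\subset K^*$, which contains $k$.

Let $\xi\in T(K^*)$ be the generic point. On $C_i$, the heights of the affine coordinates of the embedding $|H|$ add up to at least $H\cdot C_i$. Hence
$$\xi\notin T(k_0).$$

\medskip
\textsc{Step 2: The normalized pair at $\xi$ is defined over $k_0$.} Let $(Y,B_Y)$ be a connected component of the normalized pair over $\overline{k(T)}$. We apply Notation \ref{not:curve} to it over each $C_i$, with the same $N'$. Write $R^*_m$ for the ultraproduct of the spaces $R_m$, and define small elements of $R^*_m$ as above. They form a graded $k_0$-algebra $R^0$, which is closed under Wronskians.

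We claim that $R^0\otimes_{k_0}K^*\to R^*$ is injective. Let $g=\sum c_lg_l$, where $g$ and the $g_l$ are small of degree $m$ and the $g_l$ are linearly independent over $K^*$. We must show that $c_l\in k_0$. On a cover of $C_i$, let $\cE$ be the saturated subbundle of the pullback of $\cR_m$ spanned by the $g_l$. By Cramer's rule, $c_l$ is a quotient of two sections of $(\det\cE)(P)$, where $\deg P\leq\Ht(g)+\sum\Ht(g_l)$. So $\Ht(c_l)\leq\deg\cE+\deg P$. By Proposition \ref{prop:nef}, $\deg\cE$ is at most a fixed multiple of $\lambda\cdot C_i$. The claim follows from \eqref{eq:ratio}.

Fix $m\gg0$. By Lemma \ref{lem:trace}, the spaces $S^0_m$ and $S^0_{m+1}$ have small bases over $K^*$, and the quotients of elements of $S^0_{m+1}$ generate the function field $K^*(Y)$. Let $F_0$ be the field of degree zero fractions of $R^0$. Then $F_0$ and $K^*$ are linearly disjoint over $k_0$ and generate $K^*(Y)$. So it makes sense to say that a pluricanonical form is defined over $k_0$.

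Choose small $s_0,\dots,s_n\in S^0_{m+1}$ such that $\eta=\bigwedge_{l\geq 1} d(s_l/s_0)$ is non-zero. Their first order Wronskian is $\pm s_0^{n+1}\eta$, and it is small. It follows that $g/\eta^l\in F_0$ for every small form $g$ of degree $l$. Thus all small forms are defined over $k_0$, and so are the spaces $S^0_m$ and $S^0_{m+1}$. By Lemma \ref{lem:trace}(b), the space $R^*_{N'}$ is defined over $k_0$ as well. This very ample space of forms determines $Y$, and its poles determine $B_Y$.

\medskip
\textsc{Step 3: Conclusion.} As $p>2$, the hull at $\xi$ is determined by its normalized pair, by the conductor $D$, and by an involution $\tau$ of $D^\nu$ that preserves the different \cite[Propositions 5.3 and 5.12]{Kol13}. The divisor $D$ is a union of components of the boundary, so it is defined over $k_0$. With its different, $D^\nu$ is a stable pair of dimension $n-1$. Its automorphism scheme is finite by Theorem \ref{thm:stack} (or trivially if $n=1$). So $\tau$ is also defined over $k_0$.

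Consequently, all conjugates of $\xi$ under $\operatorname{Aut}(K^*/k_0)$ have isomorphic hulls. There are infinitely many conjugates, because $k_0$ is algebraically closed and $\xi\notin T(k_0)$. This contradicts maximal variation.
\end{proof}

\begin{remark}
Only Step 3 uses that $p>2$. In characteristic $2$, inseparable nodes are not described by an involution.
\end{remark}

\section{Projective moduli spaces}\label{sec:proj}

\subsection{Contraction of the pinchings}
We use three results, valid in positive characteristic.
\begin{itemize}
\item A nef line bundle on a projective scheme is \emph{endowed with a map} (EWM) if there is a morphism to a proper algebraic space that contracts exactly the subvarieties on which it is not big. It is EWM as soon as its restriction to the closure $\mathbb E$ of the union of these subvarieties is EWM \cite[Theorem 1.9]{Kee99}.
\item A finite set-theoretic equivalence relation on an algebraic space of finite type has a geometric quotient \cite[Theorem 6]{Kol12}.
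\item After perfection, line bundles and their sections satisfy descent along proper surjections \cite[Theorem 4.1]{BS17}.
\end{itemize}

\begin{theorem}\label{thm:proj}
Consider a pinched stable family over a projective $k$-scheme $S$. There is a surjection $g\colon S\to M$ onto a projective $k$-scheme whose geometric fibers are the classes. A power of $\lambda$ is the pullback of an ample line bundle on $M$.
\end{theorem}
\begin{proof}
We first construct $M$ as a proper algebraic space, by induction on $\dim S$. The case of dimension zero is clear.

\medskip
\textsc{Step 1: All components of $S$ have maximal variation.} The line bundle $\lambda$ is nef, and it is big on each component by Proposition \ref{prop:big}. So $\dim\mathbb E<\dim S$. By induction, there is a morphism from $\mathbb E$ to a proper algebraic space whose fibers are the classes in $\mathbb E$. It contracts exactly the subvarieties that do not have maximal variation. By Proposition \ref{prop:big}, $\lambda|_{\mathbb E}$ is EWM. So $\lambda$ is EWM. Let $S\to Z$ be the associated surjection with connected fibers.

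By Proposition \ref{prop:big}, a curve is contracted if and only if it lies in a class. So each fiber of $S\to Z$ lies in a class, and each class has finite image in $Z$. The image of $I_S$ in $Z\times Z$ is therefore a closed and finite equivalence relation. We let $M$ be its quotient.

\medskip
\textsc{Step 2: The general case.} Suppose that a component $S'$ does not have maximal variation. By semicontinuity, all classes in $S'$ have positive dimension. So they all meet any hyperplane section of $S'$. Replace $S'$ by such a section of smaller dimension, and repeat. We obtain a closed subset $T\subset S$ that meets every class, and whose components have maximal variation. Step 1 gives $T\to M$.

Let $\Gamma\subset S\times M$ be the reduced image of $I_S\cap(S\times T)$. The projection $\Gamma\to S$ is proper and bijective on geometric points, so it is a finite universal homeomorphism. It has an inverse up to a power of Frobenius. After replacing $M$ by a Frobenius twist, we obtain $g\colon S\to M$ with the required fibers.

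\medskip
\textsc{Step 3: Descent of $\lambda$.} For a geometric point $(s,s')$ of $I_S$, an isomorphism of the hulls induces an isomorphism $\lambda_s\cong\lambda_{s'}$. By Lemma \ref{lem:closed} we can replace $\lambda$ by a power on which all automorphisms of hulls act trivially. Then this isomorphism $\theta_{s,s'}$ is independent of choices, and it satisfies the cocycle condition.

We claim that $\theta$ is algebraic on the perfection of $I_S$. Let $I'$ be a finite normal cover of a component of $I_S$, over whose function field the two hulls are isomorphic. This defines $\theta$ at the generic point of $I'$. Over any complete DVR with algebraically closed residue field that dominates $I'$, the generic isomorphism extends to $X_1^+\cong X_2^+$, as in Lemma \ref{lem:closed}. So the generic $\theta$ extends to an isomorphism over the DVR, and its special value is the corresponding $\theta_{s,s'}$. Since $I'$ is normal, it follows that $\theta$ is an isomorphism of line bundles on all of $I'$, with the prescribed values. These values depend only on the image in $I_S$, and the claim follows by descent.

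We have $I_S=(S\times_MS)_{\mathrm{red}}$. Working \'etale locally on $M$, we see that $\lambda$ descends to the perfection of $M$. So a power of $\lambda$ equals $g^*\lambda_M$ for some line bundle $\lambda_M$.

Every subvariety of $M$ is the image of a subvariety of $S$ of the same dimension, which then has maximal variation. By Proposition \ref{prop:big}, $\lambda_M$ has positive top self-intersection on every subvariety. It is ample by the Nakai--Moishezon criterion for algebraic spaces \cite[Theorem 3.11]{Kol90}.
\end{proof}

\subsection{Application to moduli spaces}
Fix a volume $v$, and let $\cM_{n,r,v}$ be the corresponding open and closed substack of $\cM_{n,r}\otimes k$. Consider the following two statements. Their analogues in characteristic $0$ are theorems \cite{Kol23a}.
\begin{itemize}
\item \emph{Boundedness:} $\cM_{n,r,v}$ is of finite type.
\item \emph{Stable reduction:} if $V\supset k$ is a valuation ring with algebraically closed fraction field $K$, then every object of $\cM_{n,r,v}(K)$ extends to a pinched stable family over $V$.
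\end{itemize}
By Theorem \ref{thm:models}, the second statement is the extension to all valuation rings of the existence of stable models after a finite base-change.

\begin{corollary}\label{cor:moduli}
Assume boundedness and stable reduction. Then there is a projective $k$-scheme $M$ such that:
\begin{enumerate}
\item for every algebraically closed $\Omega\supset k$, the set $M(\Omega)$ is the set of isomorphism classes of $\cM_{n,r,v}(\Omega)$;
\item for every pinched stable family of volume $v$ over a $k$-scheme $T$ of finite type, the map sending a point to its hull is induced by a morphism $T_{\mathrm{perf}}\to M$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $T\to\cM_{n,r,v}$ be a morphism from an integral variety, and let $K=\overline{k(T)}$. For each valuation ring $V\supset k$ of $K$, the generic fiber extends over $V$, and hence over a finitely generated subalgebra of $V$. The space of these valuation rings is quasi-compact. So there are finitely many such subalgebras $A_1,\dots,A_l$ with the property that every $V$ contains one of them.

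Choose a finite extension of $k(T)$ over which all these data are defined. Choose a normal projective model $S_T$ of it that dominates projective closures of all the $\Spec A_i$. The preimages of the $\Spec A_i$ cover $S_T$. The families on them glue, because $S_T$ is normal and the diagonal of $\cP_{n,r}$ is finite. The resulting family contains the general fibers of the family over $T$.

By boundedness and Noetherian induction, a finite disjoint union $S$ of such varieties carries a pinched stable family whose hulls are exactly the geometric points of $\cM_{n,r,v}$. Theorem \ref{thm:proj} gives $M$ and proves (a).

For (b), apply Lemma \ref{lem:closed} to $T\sqcup S$. The graph of the classifying map is the image in $T\times M$ of a closed subset of $T\times S$. So it is closed, and it projects to $T$ by a universal homeomorphism.
\end{proof}

\end{document}
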